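\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,paralist,hyperref}

\newtheorem{thmIntro}{Theorem}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemme}[propo]{Lemma}
\theoremstyle{definition}
\newtheorem{de}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\title[Partial regularity in intrinsic Sobolev spaces]{Partial regularity and interpolation in intrinsic higher order Sobolev spaces between manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that local minimizers of the intrinsic polyharmonic energy \(\int \abs{\nabla^{k-1} du}^2\) are smooth outside a closed set of vanishing \((m-2k)\)--dimensional Hausdorff measure, for every order \(k \ge 2\), every dimension \(m\) of the domain and every closed target manifold. Minimizers are taken in the intrinsic Sobolev space of Convent and Van Schaftingen, where the Gagliardo--Nirenberg inequality fails and no Euler--Lagrange equation is available. The proof uses no monotonicity formula and extends to a range of exponents \(p \ne 2\). We also answer the interpolation question of these authors on complete domains. In particular, the intrinsic Gagliardo--Nirenberg inequality holds for maps into a compact set if and only if this set contains no nonconstant complete geodesic.
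\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The simplest higher order energies of a map \(u \colon M \to N\) that depend only on the Riemannian metrics of \(M\) and \(N\) are built from the covariant derivatives \(\nabla^1 u = du\) and \(\nabla^j u = \nabla^{j-1} du\). For \(k \ge 2\) and \(1<p<\infty\) we consider
\begin{equation}\label{energy}
E_{k,p}(u, U) = \int_U \Bigl(\abs{\nabla^k u}^p + \sum_{j=1}^{k-1} c_j \abs{\nabla^j u}^p\Bigr),
\end{equation}
with fixed constants \(c_j \ge 0\). The main case is \(p=2\) and \(c_j = 0\), in which critical points are called \emph{intrinsically polyharmonic maps}~\cite{gs}.

If \(N \subset \R^\nu\) is closed, the energy~\eqref{energy} does not control the norm of \(W^{k,p}(M,\R^\nu)\). Its natural domain is the \emph{intrinsic Sobolev space} \(\dot W^{k,p}(M,N)\), constructed by A.~Convent and J.~Van Schaftingen~\cite{cvs} after work of R.~Moser~\cite{moser} and of P.~Hornung and R.~Moser~\cite{hm} on the case \(k=2\). This space has the compactness and closure properties that the direct method requires. The price is that it contains maps such as \(x \mapsto \gamma(\abs{x}^{-\alpha})\), with \(\gamma\) a geodesic, for which \(du \notin L^{kp}\)~\cite[proposition 5.6]{cvs}. The goal of this work is to show that minimizers in this large space are nevertheless partially regular.

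For \(k=1\), partial regularity is due to R.~Schoen and K.~Uhlenbeck~\cite{su}, R.~Hardt and F.-H.~Lin~\cite{hl} and S.~Luckhaus~\cite{luckhaus}. For \(k=p=2\), Moser~\cite{moser} constructed minimizers and obtained a first partial regularity result. C.~Scheven~\cite{scheven} then proved that they belong to \(W^{2,2}_\loc\) and that their singular set has dimension at most \(m-5\), where \(m = \dim M\). The second order theory, like the one for the extrinsic energy~\cite{cwy,wang}, rests on a monotonicity formula.

For \(k \ge 3\) we know of no such formula for~\eqref{energy}. Weak solutions are smooth in the critical dimension \(m=2k\), by a theorem of A.~Gastel and C.~Scheven~\cite{gs}. Above this dimension there is a regularity criterion under additional integrability assumptions~\cite{ap}. There is also Gastel's partial regularity theorem~\cite{gastel} for minimizers of the \emph{extrinsic} energy \(\int \abs{D^k u}^2\), when \(\pi_1(N), \dotsc, \pi_{2k-1}(N)\) are trivial. Both results concern maps in \(W^{k,2}\).

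\bigbreak

Manifolds are smooth and without boundary. A map \(u \in \dot W^{k,p}_\loc(M,N)\) is a \emph{local minimizer} if every point has a relatively compact neighbourhood \(U\) such that \(E_{k,p}(u,U) \le E_{k,p}(w,U)\) for every \(w \in \dot W^{k,p}(U,N)\) that coincides with \(u\) outside a compact subset of \(U\).

\begin{thmIntro}\label{thmSmooth}
Let \(k \ge 2\), let \(M\) be a Riemannian manifold of dimension \(m\) and let \(N\) be a closed Riemannian manifold. Every local minimizer \(u \colon M \to N\) of \(E_{k,2}\) is smooth outside a closed set \(\Sigma\). This set is empty if \(m \le 2k\), and \(\mathcal{H}^{m-2k}(\Sigma) = 0\) if \(m > 2k\).
\end{thmIntro}

To our knowledge theorem~\ref{thmSmooth} is new for all \(k \ge 3\) and \(m > 2k\). The singular set can have positive \(\mathcal H^{m-2k-1}\) measure (proposition~\ref{propSharp}), so that the exponent \(m-2k\) cannot be replaced by a smaller integer.

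For other values of \(p\), the nonlinear problem reduces to the one with a Euclidean target. Let \(n = \dim N\). We say that the \emph{flat decay property} holds if there exist \(C>0\) and \(\alpha \in (0,1)\) such that every minimizer \(v \in W^{k,p}(B_1,\R^n)\) of \(\int \abs{D^k v}^p\) on the unit ball of \(\R^m\) satisfies
\begin{equation}\label{flat}
\int_{B_r} \abs{D^k v}^p \le C r^{m-kp+\alpha p} \int_{B_1} \abs{D^k v}^p \qquad \text{for } 0<r \le 1.
\end{equation}

\begin{thmIntro}\label{thmHolder}
Let \(k\), \(M\) and \(N\) be as in theorem~\ref{thmSmooth} and let \(1<p<\infty\). If the flat decay property holds, then every local minimizer of \(E_{k,p}\) is locally H\"older continuous outside a closed set \(\Sigma\). This set is empty if \(m \le kp\), and \(\mathcal{H}^{m-kp}(\Sigma) = 0\) if \(m>kp\).

The flat decay property holds if \(m < kp + \min\{p,2\}\). It also holds in every dimension if \(\abs{p-2}\) is smaller than a positive constant depending on \(m\), \(k\) and \(n\).
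\end{thmIntro}

When \(k=2\), this applies to the intrinsically \(p\)--biharmonic energy of~\cite{hm}. We do not treat boundary regularity, and we do not know whether minimizers of order \(k \ge 3\) belong to \(W^{k,2}\) across \(\Sigma\).

\bigbreak

The first difficulty is that \emph{outer variations are not admissible}. The \(k^{\text{th}}\) covariant derivative of the projection of \(u + t \varphi\) on \(N\) contains a term of size \(t \abs{du}^k\), which need not be in \(L^p\). We dominate all the derivatives of \(u\) by means of a single Riesz potential \(V\), and we perturb \(u\) only where \(V\) is small (proposition~\ref{propPotential}). This adapts Hedberg's inequality~\cite{hedberg} and the smooth truncation of potentials~\cite[chapter 3]{ah}, and it identifies the blow-up limits.

The second difficulty is that energy could concentrate where \(V\) is large. There we use only deformations of the domain, which act \emph{linearly} on covariant derivatives. We retract the domain, with one extra variable, on a skeleton of a translated grid, and we average over the translations. This gives a Caccioppoli inequality for every closed target (proposition~\ref{propCaccioppoli}). The construction is a relative of the deformation theorem~\cite{ff}, of Luckhaus's lemma~\cite{luckhaus} and of the opening and thickening of maps~\cite{bl,bpvs}.

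\bigbreak

It remains to understand when the interpolation inequality itself is true. Convent and Van Schaftingen~\cite[open question 5.1]{cvs} asked for which \(M\) and \(N\) bounded maps satisfy
\begin{equation}\label{GN}
\int_M \abs{\nabla^j u}^{\frac{kp}{j}} \le C (\osc u)^{\frac{k-j}{j}p} \int_M \abs{\nabla^k u}^p \qquad \text{for } 1 \le j \le k-1,
\end{equation}
where \(\osc u\) is the diameter of the essential range of \(u\). For complete domains the geometry of \(M\) plays no role.

\begin{thmIntro}\label{thmGN}
Let \(M\) and \(N\) be complete connected Riemannian manifolds, let \(S \subseteq N\) be closed, let \(k \ge 2\) and let \(1 \le p<\infty\). The following statements are equivalent.
\begin{enumerate}[(i)]
\item There exists \(C>0\) such that~\eqref{GN} holds for every bounded \(u \in \dot W^{k,p}(M,N)\) with values in \(S\).
\item There exists \(C>0\) such that every curve \(c \in W^{k,p}([0,1],N)\) with values in \(S\) satisfies
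\(\max \abs{\dot c} \le C (\osc c + \norm{\nabla^k c}_{L^p})\).
\end{enumerate}
If \(S\) is compact, they hold if and only if \(S\) contains no nonconstant geodesic defined on the whole of \(\R\). They hold with \(S=N\) if \(N\) is a Cartan--Hadamard manifold.
\end{thmIntro}

\section{Calculus in intrinsic Sobolev spaces}

Until section~\ref{sectionGN}, the manifold \(N\) is closed and isometrically embedded in \(\R^\nu\). We fix \(\Pi \in C^\infty_c(\R^\nu,\R^\nu)\) that coincides near \(N\) with the nearest point projection, and we set \(P = D\Pi\). For \(y \in N\), the map \(P(y)\) is the orthogonal projection on \(T_yN\).

\subsection{Absolute continuity on lines}
A measurable map \(w\) into a manifold \(Y\) is \emph{colocally weakly differentiable} if \(h \circ w \in W^{1,1}_\loc\) for every \(h \in C^1_c(Y)\). It then has a measurable derivative, from which \(D(h \circ w)\) is computed by the chain rule~\cite{cvs1}. Let \(\nabla^1 u\) be this derivative for \(w=u\). If \(\nabla^j u\) is colocally weakly differentiable as a map into \((\otimes^j T^*M) \otimes TN\), then \(\nabla^{j+1}u\) is the vertical part of its derivative. The space \(\dot W^{k,p}(M,N)\) consists of the maps for which \(\nabla^1 u, \dotsc, \nabla^k u\) exist and \(\abs{\nabla^k u} \in L^p(M)\)~\cite[proposition 3.8 and definition 3.3]{cvs}.

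We shall work with an equivalent description. Let \(\Omega \subseteq \R^m\) be open.

\begin{de}
A measurable function \(w\) belongs to \(AC^1(\Omega)\) if, on almost every line parallel to a coordinate axis, it agrees almost everywhere with a locally absolutely continuous function. It belongs to \(AC^k(\Omega)\) if moreover its partial derivatives belong to \(AC^{k-1}(\Omega)\).
\end{de}

No integrability on \(\Omega\) is required. The class \(AC^k\) contains \(W^{k,1}_\loc\) and is stable under products and under composition on the left with smooth maps, with the usual formulas. If two functions in \(AC^k\) agree on a measurable set, then their derivatives agree almost everywhere on this set.

Given a smooth metric on \(\Omega\) and \(u \in AC^k(\Omega)\) with values in \(N\), we set \(\nabla^1 u = Du\) and \(\nabla^{j+1} u = P(u) D\nabla^j u - \Gamma * \nabla^j u\). The last term is linear in \(\nabla^j u\) and comes from the Christoffel symbols of \(\Omega\). Since \(\nabla^j u = P(u) \nabla^j u\), we have
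\begin{equation}\label{gauss}
D \nabla^j u = \nabla^{j+1} u + D(P \circ u) \nabla^j u + \Gamma * \nabla^j u.
\end{equation}

\begin{propo}\label{propACL}
Let \(1 \le p<\infty\). A map \(u \colon \Omega \to N\) belongs to \(\dot W^{k,p}_\loc(\Omega,N)\) if and only if \(u \in AC^k(\Omega)\) and \(\nabla^j u \in L^p_\loc\) for \(1 \le j \le k\). In this case, for \(1 \le j<k\), the map \(\nabla^j u\) is a product of two functions in \(W^{1,p}_\loc\), and
\begin{equation}\label{kato}
\abs{\nabla^j u} \in W^{1,p}_\loc(\Omega), \qquad \bigl\lvert D \abs{\nabla^j u} \bigr\rvert \le \abs{\nabla^{j+1}u}.
\end{equation}
\end{propo}

\begin{proof}
We write \(X_j = \nabla^j u\) and \(\langle X \rangle = (1+\abs{X}^2)^{1/2}\). Assume that \(u \in AC^k\) and that all the \(X_j\) are in \(L^p_\loc\). By~\eqref{gauss}, for \(j<k\) and \(h \in C^1_c\) the function \(h(x,u,X_j) \in AC^1\) has integrable partial derivatives, and is thus weakly differentiable. Hence \(u \in \dot W^{k,p}_\loc\). Since the connection is metric, the inequality in~\eqref{kato} holds along lines, and~\eqref{kato} follows.

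Conversely, let \(u \in \dot W^{k,p}_\loc\). The colocal derivative of \(X_j\) is the right-hand side of~\eqref{gauss}. Assume that \(X_{j+1} \in L^p_\loc\). The smooth truncations of \(\langle X_j \rangle\) are weakly differentiable, with gradients bounded by \(\abs{X_{j+1}}\). In each ball they are uniformly bounded on a set of positive measure. By the Poincar\'e inequality, \(\langle X_j \rangle \in W^{1,p}_\loc\). By downward induction, all the \(X_j\) are in \(L^p_\loc\).

Next let \(\psi \in C^\infty_c(\R)\) be equal to \(1\) near \(0\). The gradient of \(\psi(\langle X_j \rangle/t) X_j/\langle X_j \rangle\) is locally bounded by \(C(1+\abs{Du}+\abs{X_{j+1}})\), uniformly in \(t \ge 1\). Thus \(X_j/\langle X_j \rangle \in W^{1,p}_\loc\). It follows that \(X_j \in AC^1\) and that~\eqref{gauss} holds on lines. By induction, \(D^j u\) is a smooth function of \((x,u,X_1,\dotsc,X_j)\) for \(j \le k\), so that \(u \in AC^k\).
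\end{proof}

A change of the metric on \(\Omega\) modifies \(\nabla^j u\) by a linear combination of \(\nabla^1 u, \dotsc, \nabla^{j-1}u\) with smooth coefficients. The local space is therefore independent of this metric.

\begin{lemme}\label{lemSubmersion}
Let \(u \in \dot W^{k,p}_\loc(\Omega,N)\) and let \(\Psi \colon O \to \Omega\) be a smooth submersion defined on an open subset of a Euclidean space. Then \(u \circ \Psi \in AC^k(O)\), and its derivatives are given by the classical chain rule. For \(j<k\), the covariant derivative of \((\nabla^j u) \circ \Psi\) is \(((\nabla^{j+1}u) \circ \Psi)[D\Psi]\).
\end{lemme}

\begin{proof}
Locally, \(\Psi\) is a diffeomorphism followed by a projection. Composition with \(\Psi\) thus preserves \(W^{1,1}_\loc\), the chain rule and negligible sets. We apply this to \(u\) and to the factors of \(\nabla^j u\) given by proposition~\ref{propACL}.
\end{proof}

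\subsection{Linearization and scaled energies}
From here to the end of section~\ref{sectionDecay}, the domain is the Euclidean unit ball \(B_1 \subset \R^m\) and \(1<p<\infty\). We write \(\abs{Ju}^p = \sum_{j=1}^k \abs{\nabla^j u}^p\), and we denote by \(\mathcal W\) the set of maps \(u \in AC^k(B_1)\) with values in \(N\) such that \(\abs{Ju} \in L^p(B_1)\).

A \emph{monomial} is a product of components of derivatives of \(u\), multiplied by a smooth function of \((x,u)\). Its \emph{weight} is the sum of the orders of its factors. By induction from~\eqref{gauss},
\begin{equation}\label{monomials}
D^j u - \nabla^j u \text{ is a sum of monomials of weight \(j\) with at least two factors}.
\end{equation}
The factors can be taken among \(\nabla^1 u, \dotsc, \nabla^{j-1}u\), or among \(Du, \dotsc, D^{j-1}u\).

\begin{lemme}\label{lemLinear}
Let \(y \in N\), let \(\xi \in AC^k(B_1)\) and assume that \(w = \Pi(y+\xi)\) takes its values in \(N\). At almost every point at which \(\abs{D^j \xi} \le K b h^j\) for \(0 \le j \le k\), with some numbers \(b \in (0,1]\) and \(h>0\), we have
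\[
\abs{\nabla^j w - P(y) D^j \xi} \le C_K b^2 h^j \qquad \text{for } 1 \le j \le k.
\]
\end{lemme}

\begin{proof}
By the chain rule, \(D^j w = P(y+\xi) D^j \xi + O(b^2h^j) = P(y) D^j \xi + O(b^2 h^j)\). In particular \(\abs{D^j w} \le C b h^j\), and we conclude by~\eqref{monomials}.
\end{proof}

For \(0<r \le 1\) we define the scaled energies
\[
\Theta_j(u,r) = r^{j-m/p} \norm{\nabla^j u}_{L^p(B_r)}, \qquad \Theta(u,r) = \sum_{j=1}^k \Theta_j(u,r).
\]
We use the same notation, with \(D^j\) in place of \(\nabla^j\), for maps into a Euclidean space.

\begin{lemme}\label{lemLower}
If \(\Theta_k(u,r) \to 0\) as \(r \to 0\), then \(\Theta(u,r) \to 0\). If \(\alpha \in (0,1)\) and \(\Theta_k(u,r) \le K r^\alpha\) for \(0<r \le 1\), then \(\Theta(u,r) \le C_\alpha (K+\Theta(u,1)) r^\alpha\).
\end{lemme}

\begin{proof}
We compare \(\abs{\nabla^j u}\) with its mean on \(B_r\). By~\eqref{kato} and the Poincar\'e inequality,
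\[
\Theta_j(u,r/2) \le 2^{-j} \Theta_j(u,r) + C \Theta_{j+1}(u,r) \qquad \text{for } 1 \le j<k.
\]
Both assertions follow by iteration and downward induction on \(j\).
\end{proof}

\subsection{Pointwise interpolation by a potential}
From here to the end of section~\ref{sectionDecay} we assume that \(kp \le m\), so that \(k<m\). We write \(I_s f(x) = \int \abs{x-z}^{s-m} f(z)\,dz\). The next proposition replaces the Gagliardo--Nirenberg inequality.

\begin{propo}\label{propPotential}
Let \(u \in \mathcal W\) with \(\eps = \Theta(u,1)>0\), and let \(f = 1_{B_1}(\eps+\sum_{j=1}^k \abs{\nabla^j u})\). Let \(V = C_0 I_k f\), where \(C_0\) is a sufficiently large constant. There exist \(y \in N\) and \(F \in L^p(B_1)\) such that
\[
\norm{u-y}_{L^p(B_1)} \le C \norm{Du}_{L^p(B_1)}, \qquad \norm{V}_{W^{k,p}(B_1)} + \norm{F}_{L^p(B_1)} \le C \eps,
\]
and such that, with \(H = (F/V)^{1/k}\), almost everywhere in \(B_1\)
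\begin{equation}\label{pointwise}
\eps \le V \le F, \qquad \abs{u-y} \le V, \qquad \abs{\nabla^j u} + \abs{D^j V} \le V H^j \quad \text{for } 1 \le j \le k.
\end{equation}
The constants do not depend on \(u\).
\end{propo}

Note that \(H \ge 1\) and \(VH^k = F\). By~\eqref{monomials}, almost everywhere on \(\{V \le 1\}\),
\begin{equation}\label{small}
\abs{D^j(u-y)} \le C V H^j \quad (0 \le j \le k), \qquad \abs{D^j u - \nabla^j u} \le C V F \quad (1 \le j \le k).
\end{equation}
For the same reason, \(u \in W^{k,p}(B_1,\R^\nu)\) whenever \(V\) is bounded.

\begin{proof}[Proof of proposition~\ref{propPotential}]
Let \(y \in N\) be a point closest to the mean \(\bar u\) of \(u\). Then \(\abs{y-\bar u} \le \fint_{B_1} \abs{u-\bar u}\), and the first estimate is the Poincar\'e inequality.

Every \(g \in W^{1,1}(B_1)\) satisfies \(\abs{g-\bar g} \le C I_1(1_{B_1}\abs{Dg})\) almost everywhere in \(B_1\). Moreover \(\eps+\norm{f}_{L^1} \le C I_s f\) in \(B_1\) for \(1 \le s \le k\), and \(I_1 I_s\) is a multiple of \(I_{s+1}\) for \(1 \le s<k\). By~\eqref{kato} and downward induction, we get
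\[
\abs{\nabla^j u} \le C I_{k-j} f \quad (1 \le j<k), \qquad \eps+\abs{u-y} \le C I_k f.
\]
This determines \(C_0\).

We also have \(\abs{D^j V} \le C I_{k-j}f\) for \(j<k\), and \(\norm{D^k V}_{L^p} \le C \norm{f}_{L^p}\) by the Calder\'on--Zygmund inequality. Let \(\mathcal M f\) be the maximal function of \(f\). Then \(V \le C \mathcal Mf\) in \(B_1\). For \(1 \le j<k\), splitting the integral at distance \(\varrho\) gives
\[
I_{k-j} f \le C(\varrho^{k-j} \mathcal M f + \varrho^{-j} V).
\]
The choice \(\varrho^k = V/\mathcal Mf\) yields \(I_{k-j}f \le C V (\mathcal Mf/V)^{j/k}\). We take \(F = C_1(\mathcal Mf+\abs{D^k V})\) with \(C_1\) large, and we apply the maximal function theorem.
\end{proof}

\section{A Caccioppoli inequality}

The metric of the domain and the lower order terms of the energy will be treated as perturbations.

\begin{de}
A map \(u \in \mathcal W\) is an \emph{\(\omega\)--minimizer} if, for every \(s<1\) and every \(w \in \mathcal W\) such that \(w=u\) outside \(B_s\),
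\[
\int_{B_s} \abs{\nabla^k u}^p \le \int_{B_s} \abs{\nabla^k w}^p + \omega \int_{B_s} \bigl(\abs{Ju}^p+\abs{Jw}^p\bigr).
\]
\end{de}

If \(u\) is an \(\omega\)--minimizer and \(0<r \le 1\), then so is \(u(r\,\cdot)\), and \(\Theta_j(u(r\,\cdot),1) = \Theta_j(u,r)\).

\begin{propo}\label{propCaccioppoli}
There exists \(C_*>0\) with the following property. For every \(\delta>0\) there exists \(\eps_\delta>0\) such that every \(\frac12\)--minimizer with \(\Theta(u,1) \le \eps_\delta\) satisfies
\[
\Theta_k(u,\tfrac12) \le \delta\, \Theta_k(u,1) + C_* \sum_{j=1}^{k-1} \Theta_j(u,1).
\]
\end{propo}

The competitors are provided by the following lemma. We write \(\Lambda = \sum_{j<k} \int_{B_1} \abs{\nabla^j u}^p\).

\begin{lemme}[Cutting lemma]\label{lemCut}
Let \(\frac12 \le r<s<1\) and \(d=s-r\). If \(u \in \mathcal W\) and if \(\eps = \Theta(u,1)\) is smaller than a positive constant depending on \(d\), then there exists \(w \in \mathcal W\) such that \(w=u\) outside \(B_s\) and
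\[
\int_{B_s} \abs{Jw}^p \le C \int_{B_s \setminus B_r} \abs{\nabla^k u}^p + C d^{-kp} \bigl(\Lambda+\eps^{3p/2}\bigr).
\]
The constant \(C\) does not depend on \(r\), \(s\) or \(u\).
\end{lemme}

Let \(\ell = \lfloor kp \rfloor\), so that \(2 \le \ell \le m\). We first construct a singular map from \(\R^{m+1}\) into the \(\ell\)--skeleton of the unit grid. Let \(Z\) be the set of points of \(\R^{m+1}\) that have at least \(\ell+1\) coordinates in \(\frac12+\Z\). We fix \(h \in C^\infty(\R,[0,1])\) such that \(h=0\) on \((-\infty,-\frac12]\) and \(h=1\) on \([\frac12,\infty)\).

\begin{lemme}\label{lemRetraction}
There exist smooth maps \(\rho \colon \R^{m+1} \setminus Z \to (0,1]\) and \(R \colon \R^{m+1} \setminus Z \to \R^{m+1}\) such that
\begin{enumerate}[(i)]
\item \(\rho\) and \(R-\mathrm{id}\) are \(\Z^{m+1}\)--periodic, and \(\abs{R_i(z)-z_i} \le 1\) for every \(i\),
\item at most \(\ell\) coordinates of \(R(z)\) are not integers,
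\item \(\abs{D^j R} \le C \rho^{-j}\) for \(1 \le j \le k\), and \(\rho^{-kp}\) is integrable on \((0,1)^{m+1}\).
\end{enumerate}
\end{lemme}

\begin{proof}
Let \(s_i\) be the distance from \(z_i\) to \(\frac12+\Z\), and let \(s_*\) be the \((\ell+1)^{\text{th}}\) smallest of these numbers. For a set \(I\) of \(\ell+1\) indices, let \(g_I = \sum_{i \in I} \cos^2 \pi z_i\). We define \(\rho = c\,(\sum_I g_I^{-1})^{-1/2}\). This function is comparable to \(s_*\), and we choose \(c\) so that \(\rho \le s_* \le \frac12\). Since \(\abs{D^j g_I} \le C g_I^{1-j/2} \le C g_I \rho^{-j}\), we have \(\abs{D^j \rho} \le C \rho^{1-j}\). We set
\[
R_i(z) = \lfloor z_i \rfloor + h\Bigl(\frac{z_i-\lfloor z_i \rfloor-\frac12}{\rho(z)}\Bigr).
\]
If \(s_i \ge \rho/2\), and in particular if \(s_i \ge \frac14\), then \(R_i(z)\) is the integer closest to \(z_i\). Hence \(R\) is smooth. At most \(\ell\) indices satisfy \(s_i<\rho/2\), which gives (ii). The bounds on \(D^jR\) follow from those on \(D^j\rho\). Finally, \(\rho\) is comparable to the distance to \(Z\), which has codimension \(\ell+1>kp\).
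\end{proof}

\begin{proof}[Proof of lemma~\ref{lemCut}]
We may assume that \(\eps>0\). Let \(y\), \(V\), \(F\) and \(H\) be given by proposition~\ref{propPotential}, and let \(A = B_s \setminus \overline{B_r}\).

\emph{Step 1: a family of competitors.} We choose \(\zeta \in C^\infty_c(A,[0,1])\) equal to \(1\) on \(B_{s-d/3} \setminus B_{r+d/3}\). We also choose \(t \in C^\infty(\R^m)\) equal to \(-2\) on \(B_{r+d/3}\) and to \(2\) outside \(B_{s-d/3}\). We can ensure that \(\abs{D^j \zeta}+\abs{D^j t} \le C d^{-j}\). We write \(z=(z',z_{m+1})\) and \(q(z) = R'(z)-z' \in [-1,1]^m\). Let \(\eta = cd\), with \(c=c(m)\) so small that \(\eta \sqrt m \abs{D\zeta} \le \frac12\). For \(a \in (0,1)^{m+1}\) we define
\begin{gather*}
z_a(x) = \bigl(x/\eta,t(x)\bigr)+a, \qquad \Phi_a(x) = x+\eta\,\zeta(x)\,q(z_a(x)),\\
\sigma_a(x) = h\bigl(R_{m+1}(z_a(x))-\tfrac12\bigr), \qquad w_a = \Pi\bigl(y+\sigma_a\,(u \circ \Phi_a-y)\bigr).
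\end{gather*}
Then \(w_a=y\) in \(B_r\) and \(w_a=u\) outside \(B_s\).

For fixed \(z \notin Z\), the map \(x \mapsto x+\eta \zeta(x) q(z)\) is a diffeomorphism of \(\R^m\) that preserves \(A\) and \(B_1\), with Jacobian at least \(\frac12\). Hence \((x,a) \mapsto \Phi_a(x)\) is a submersion on the set where \(z_a(x) \notin Z\), and lemma~\ref{lemSubmersion} applies there. The complement of this set is a locally finite union of submanifolds of codimension \(\ell+1 \ge 2\), so that almost every coordinate line avoids it. By Fubini's theorem, for almost every \(a\) we have \(w_a \in AC^k(B_1)\), and the inequalities~\eqref{pointwise} and~\eqref{small} can be evaluated at \(\Phi_a(x)\) for almost every \(x\).

\emph{Step 2: good translations.} Let \(K\) be the set of points of \(\R^m\) with at most \(\ell-1\) noninteger coordinates. If \(0<\sigma_a(x)<1\), then \(\zeta(x)=1\) and \(R_{m+1}(z_a(x)) \notin \Z\). By lemma~\ref{lemRetraction}~(ii),
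\[
\Phi_a(x) = \eta\bigl(R'(z_a(x))-a'\bigr) \in K_a := \eta(K-a').
\]
The set \(K_a \cap B_1\) is covered by finitely many cubes of dimension \(\ell-1<kp\). The Sobolev embedding on these cubes and Fubini's theorem give
\[
\int_{(0,1)^{m+1}} \sup_{K_a \cap B_1} V^p \,da \le C_d \norm{f}_{L^p}^p \le C_d\, \eps^p.
\]
Here \(V\) is defined everywhere by its integral. The estimate is first obtained for bounded \(f\), for which \(V\) is continuous, and then in general by monotone convergence.

We call \(a\) \emph{good} if \(V \le \eps^{1/2}\) on \(K_a \cap B_1\). If \(\eps\) is small, the good translations have measure at least \(\frac12\). For almost all of them \(w_a\) takes its values in \(N\), because \(\abs{u-y} \le V\).

\emph{Step 3: pointwise estimate.} Let \(a\) be good and write \(\rho\) for \(\rho(z_a(x))\). For \(1 \le j \le k\),
\[
\abs{D^j \Phi_a} \le C d\,(d\rho)^{-j}, \qquad \abs{D^j \sigma_a} \le C (d\rho)^{-j}.
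\]
We claim that, almost everywhere in \(A\),
\begin{equation}\label{cutPointwise}
\abs{Jw_a} \le C (d\rho)^{-k}\, G \circ \Phi_a, \qquad \text{where } G = \abs{u-y}+\sum_{i=1}^k d^i \abs{\nabla^i u}+\eps^{1/2}F.
\end{equation}
On \(\{\sigma_a=0\}\) the left-hand side vanishes. On \(\{\sigma_a=1\}\) we have \(w_a = u \circ \Phi_a\). By lemma~\ref{lemSubmersion}, \(\nabla^j(u \circ \Phi_a)\) is a sum of terms
\[
((\nabla^i u) \circ \Phi_a)[D^{t_1}\Phi_a,\dotsc,D^{t_i}\Phi_a], \qquad t_1+\dotsb+t_i=j,
\]
and~\eqref{cutPointwise} follows. On \(\{0<\sigma_a<1\}\) we have \(V \circ \Phi_a \le \eps^{1/2} \le 1\). By~\eqref{small}, the map \(\xi = \sigma_a(u \circ \Phi_a-y)\) satisfies there, for \(0 \le j \le k\),
\[
\abs{D^j \xi} \le C (d\rho)^{-j} \sum_{i=0}^j d^i \abs{D^i(u-y)} \circ \Phi_a \le C (d\rho)^{-j} (VH^j) \circ \Phi_a.
\]
Lemma~\ref{lemLinear} then gives \(\abs{\nabla^j w_a} \le \abs{D^j \xi}+C(d\rho)^{-k}(VF) \circ \Phi_a\). The first bound on \(D^j\xi\) and the second inequality in~\eqref{small} yield~\eqref{cutPointwise}.

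\emph{Step 4: averaging.} For fixed \(x\), the point \(z_a(x)\) runs through a fundamental domain of \(\Z^{m+1}\). By periodicity and the bound on the Jacobian,
\begin{align*}
\int_{(0,1)^{m+1}} \int_A \rho(z_a)^{-kp}\, G^p \circ \Phi_a \,dx\,da
&= \int_{(0,1)^{m+1}} \rho(z)^{-kp} \int_A G\bigl(x+\eta\zeta(x)q(z)\bigr)^p dx\,dz\\
&\le C \int_A G^p.
\end{align*}
Thus \(\int_{B_s} \abs{Jw_a}^p \le C d^{-kp} \int_A G^p\) for a set of good \(a\) of positive measure. We conclude with the bounds on \(\norm{u-y}_{L^p}\) and \(\norm{F}_{L^p}\) from proposition~\ref{propPotential}.
\end{proof}

\begin{proof}[Proof of proposition~\ref{propCaccioppoli}]
Let \(\phi(r) = \int_{B_r} \abs{\nabla^k u}^p\) and \(\eps = \Theta(u,1)\). Comparing \(u\) with the map \(w\) of lemma~\ref{lemCut}, we get \(\phi(s) \le 3\int_{B_s}\abs{Jw}^p+\Lambda\). Hence, if \(\eps\) is small depending on \(s-r\),
\[
\phi(r) \le C_1\bigl(\phi(s)-\phi(r)\bigr)+C_1(s-r)^{-kp}\bigl(\Lambda+\eps^{3p/2}\bigr).
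\]
We fill the hole in the manner of Widman. With \(\vartheta = C_1/(C_1+1)\),
\[
\phi(r) \le \vartheta \phi(s)+(s-r)^{-kp}\bigl(\Lambda+\eps^{3p/2}\bigr).
\]
Choose \(\tau<1\) such that \(\vartheta\tau^{-kp}<1\), and apply this inequality to the radii \(1-\tau^i/2\), \(0 \le i \le i_0\). If \(\eps\) is small depending on \(i_0\), we obtain
\[
\phi(\tfrac12) \le \vartheta^{i_0}\phi(1)+C\bigl(\Lambda+\eps^{3p/2}\bigr),
\]
with \(C\) independent of \(i_0\). Since \(\eps^{3p/2} \le C\eps^{p/2}(\phi(1)+\Lambda)\), it suffices to take \(i_0\) large and then \(\eps_\delta\) small.
\end{proof}

\section{Decay of the energy}\label{sectionDecay}

\begin{propo}\label{propDecay}
If the flat decay property holds, there exist \(\theta \in (0,\frac12)\) and \(\eps_0>0\) such that every \(\eps_0\)--minimizer with \(\Theta(u,1) \le \eps_0\) satisfies \(\Theta(u,\theta) \le \frac12\Theta(u,1)\).
\end{propo}

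We first identify the blow-up limits, without using any equation.

\begin{lemme}\label{lemBlowup}
Let \(u_i\) be \(\omega_i\)--minimizers such that \(\omega_i \to 0\) and \(0<\eps_i = \Theta(u_i,1) \to 0\). There exist \(y \in N\) and a minimizer \(v \in W^{k,p}(B_1,T_yN)\) of \(\int \abs{D^k v}^p\) such that \(\Theta(v,1) \le 1\) and, along a subsequence,
\[
\eps_i^{-1}\nabla^j u_i \to D^j v \quad \text{in } L^p(B_1), \qquad \text{for } 1 \le j<k.
\]
\end{lemme}

\begin{proof}
Let \(y_i\), \(V_i\), \(F_i\) and \(H_i\) be given by proposition~\ref{propPotential}. We may assume that \(y_i \to y\). We set \(v_i = (u_i-y_i)/\eps_i\).

\emph{Step 1: truncation.} The number of disjoint intervals \((\lambda,2\lambda)\) that fit in \([\eps_i^{1/2},\eps_i^{1/4}]\) tends to infinity. Since \(\norm{F_i}_{L^p} \le C\eps_i\), we can choose \(\lambda_i \in [\eps_i^{1/2},\eps_i^{1/4}]\) such that
\[
\int_{T_i} F_i^p = o(\eps_i^p), \qquad \text{where } T_i = \{\lambda_i<V_i<2\lambda_i\} \cap B_1.
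\]
Let \(\chi_i = \psi(V_i/\lambda_i)\), where \(\psi \in C^\infty(\R,[0,1])\) equals \(1\) on \((-\infty,1]\) and \(0\) on \([2,\infty)\). Then \(\chi_i \to 1\) in measure, because \(\eps_i/\lambda_i \to 0\). By~\eqref{pointwise},
\begin{equation}\label{cutoff}
\abs{D^j \chi_i} \le C H_i^j\, 1_{T_i} \qquad \text{for } 1 \le j \le k.
\end{equation}
Together with~\eqref{small}, this gives, for \(1 \le j \le k\),
\[
\abs{D^j(\chi_i v_i)-\chi_i D^j v_i} \le C\eps_i^{-1}F_i 1_{T_i}, \qquad \abs{\chi_i D^j v_i-\eps_i^{-1}\chi_i\nabla^j u_i} \le C\lambda_i\eps_i^{-1}F_i.
\]
Both right-hand sides tend to \(0\) in \(L^p\). Moreover \(\abs{v_i} \le V_i/\eps_i\). Thus \((\chi_i v_i)\) is bounded in \(W^{k,p}(B_1)\), and a subsequence converges to some \(v\), weakly in \(W^{k,p}\) and strongly in \(W^{k-1,p}\). It follows that
\begin{equation}\label{convergences}
\chi_i D^j v_i \to D^j v \quad (0 \le j<k), \qquad \eps_i^{-1}\chi_i\nabla^j u_i \rightharpoonup D^j v \quad (1 \le j \le k)
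\end{equation}
in \(L^p\), and the second convergence is strong if \(j<k\). In particular \(\Theta(v,1) \le 1\).

For \(1 \le j<k\), the functions \(\eps_i^{-1}\abs{\nabla^j u_i}\) are bounded in \(W^{1,p}\) by~\eqref{kato}. Their \(p^{\text{th}}\) powers are thus equiintegrable, and the factor \(\chi_i\) can be removed. Finally, the component of \(u_i-y_i\) normal to \(T_{y_i}N\) is \(O(\abs{u_i-y_i}^2)\). That of \(\chi_i v_i\) is thus \(O(\lambda_i V_i/\eps_i)\), so that \(v\) takes its values in \(T_yN\).

\emph{Step 2: minimality.} Let \(\varphi \in C^\infty_c(B_1,T_yN)\), and let \(\zeta \in C^\infty_c(B_1,[0,1])\) be equal to \(1\) near the support of \(\varphi\). Given \(\delta \in (0,1)\), take \(v^* \in C^\infty(\overline{B_1},T_yN)\) such that \(\norm{v^*-v}_{W^{k,p}} \le \delta\). We define
\[
\xi_i = u_i-y_i+\eps_i\chi_i\zeta\,(v^*+\varphi-v_i), \qquad w_i = \Pi(y_i+\xi_i).
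\]
Then \(w_i \in AC^k\), and \(w_i=u_i\) wherever \(\zeta=0\) or \(V_i \ge 2\lambda_i\). On \(\{V_i<2\lambda_i\}\), by~\eqref{small}, \eqref{cutoff} and the inequality \(\eps_i \le V_i\), we have
\[
\abs{D^j\xi_i} \le C V_i H_i^j \qquad \text{for } 0 \le j \le k,
\]
where \(C\) may depend on \(v^*\), \(\varphi\) and \(\zeta\). Hence \(w_i\) takes its values in \(N\) for large \(i\). By lemma~\ref{lemLinear}, \(\abs{Jw_i} \le CF_i\), so that \(w_i \in \mathcal W\).

Lemma~\ref{lemLinear}, applied to \(\xi_i\) and to \(u_i-y_i\), also shows that on \(\{V_i<2\lambda_i\}\)
\[
\nabla^k w_i = P(y_i)D^k\xi_i+O(\lambda_iF_i), \qquad \nabla^k u_i = P(y_i)D^k u_i+O(\lambda_iF_i).
\]
By the Leibniz rule, with \(*\) denoting fixed bilinear expressions,
\[
D^k\xi_i = (1-\chi_i\zeta)D^ku_i+\eps_i\chi_i\zeta D^k(v^*+\varphi)+\eps_i\chi_i\sum_{j<k}D^{k-j}\zeta * D^j(v^*-v_i)+O(F_i1_{T_i}).
\]
Using~\eqref{convergences} and \(P(y_i) \to P(y)\), we conclude that in the whole ball
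\[
\eps_i^{-1}\nabla^k w_i = (1-\chi_i\zeta)\,\eps_i^{-1}\nabla^k u_i+\chi_i\zeta D^k(v^*+\varphi)+e_i, \qquad \limsup_{i\to\infty}\norm{e_i}_{L^p} \le C'\delta.
\]
Here \(C'\) depends on \(\zeta\) and \(\varphi\), but not on \(\delta\) or \(v^*\).

Since \(u_i\) is an \(\omega_i\)--minimizer, \(\int\abs{\nabla^ku_i}^p \le \int\abs{\nabla^kw_i}^p+o(\eps_i^p)\). By the convexity of \(\abs{\cdot}^p\), after enlarging \(C'\),
\[
\limsup_{i\to\infty}\int_{B_1}\chi_i\zeta\,\abs{\eps_i^{-1}\nabla^ku_i}^p \le \int_{B_1}\zeta\abs{D^k(v^*+\varphi)}^p+C'\delta.
\]
By~\eqref{convergences} and the inequality \(\chi_i \ge \chi_i^p\), the left-hand side is at least \(\int\zeta\abs{D^kv}^p\). Letting \(\delta \to 0\), we obtain \(\int\zeta\abs{D^kv}^p \le \int\zeta\abs{D^k(v+\varphi)}^p\). Since \(\zeta=1\) on the support of \(\varphi\), the map \(v\) is a minimizer.
\end{proof}

\begin{proof}[Proof of proposition~\ref{propDecay}]
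Fix \(\theta \in (0,\frac12)\) and assume that no \(\eps_0\) is suitable. Then there is a sequence as in lemma~\ref{lemBlowup} such that \(\Theta(u_i,\theta)>\eps_i/2\). For every \(\delta>0\) and all large \(i\), proposition~\ref{propCaccioppoli} applied to \(u_i(2\theta\,\cdot)\) gives
\[
\Theta_k(u_i,\theta) \le \delta\,(2\theta)^{k-m/p}\eps_i+C_*\sum_{j<k}\Theta_j(u_i,2\theta).
\]
We divide by \(\eps_i\), and we let \(i \to \infty\) and then \(\delta \to 0\). By lemma~\ref{lemBlowup}, \eqref{flat} and lemma~\ref{lemLower},
\[
\tfrac12 \le \Theta(v,\theta)+C_*\Theta(v,2\theta) \le C\theta^\alpha,
\]
with \(C\) independent of \(\theta\). This is impossible for small \(\theta\).
\end{proof}

\section{Partial regularity}

\subsection{H\"older continuity}
We begin with the last assertion of theorem~\ref{thmHolder}.

\begin{lemme}\label{lemFlat}
The flat decay property holds if \(m<kp+\min\{p,2\}\), or if \(\abs{p-2}\) is small enough.
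\end{lemme}

\begin{proof}
The case \(m<kp\) is trivial, so we assume that \(m \ge kp\). We normalize \(\int_{B_1}\abs{D^kv}^p=1\) and subtract a polynomial, so that \(\norm{v}_{W^{k,p}} \le C\). Let \(W = \abs{D^kv}^{p/2-1}D^kv\) and \(Y = \abs{D^kv}^{p-2}D^kv\). Let \(\Delta_h g = g(\cdot+h)-g\), and let \(\zeta \in C^\infty_c(B_1,[0,1])\) equal \(1\) on \(B_{3/4}\). For small \(h\), we test the equation \(\operatorname{div}^kY=0\) with \(\Delta_{-h}(\zeta^{2k}\Delta_hv)\). Since \(\Delta_hY \cdot \Delta_hD^kv \ge c\abs{\Delta_hW}^2\), we get
\[
\int\zeta^{2k}\abs{\Delta_hW}^2 \le C\int\zeta^k\abs{\Delta_hY}\sum_{j<k}\abs{\Delta_hD^jv}.
\]
The last sum has \(L^p\) norm at most \(C\abs{h}\). If \(p \ge 2\), then \(\abs{\Delta_hY} \le C\abs{\Delta_hW}(\abs{D^kv}+\abs{D^kv(\cdot+h)})^{p/2-1}\). If \(p \le 2\), then \(\abs{\Delta_hY} \le C\abs{\Delta_hW}^{2(p-1)/p}\). In both cases H\"older's inequality yields
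\begin{equation}\label{nikolskii}
\int_{B_{3/4}}\abs{\Delta_hW}^2 \le C\abs{h}^{\min\{p,2\}},
\end{equation}
with a constant that is uniform for \(\frac32 \le p \le 3\). By the embedding theorem for Nikol'ski\u\i{} spaces, \(W\) is bounded in \(L^q(B_{1/2})\) whenever \(m(1-2/q)<\min\{p,2\}\). Thus \(\int_{B_r}\abs{W}^2 \le C_\beta r^\beta\) for every \(\beta<\min\{p,2\}\), which proves the first assertion.

Now let \(p_i \to 2\) and let \(v_i\) be normalized minimizers for the exponent \(p_i\). By~\eqref{nikolskii}, a subsequence of \((W_i)\) converges in \(L^2(B_{1/2})\) and almost everywhere to some \(W\). By equiintegrability, \(D^kv_i\) and \(Y_i\) both converge to \(W\) in \(L^1(B_{1/2})\). Therefore \(W\) is the \(k^{\text{th}}\) derivative of a polyharmonic map, and \(\abs{W} \le C\) on \(B_{1/4}\). Fix \(\theta<\frac14\) with \(C^2\abs{B_\theta}<\theta^{m-1}\). Arguing by contradiction, we see that for \(p\) close to \(2\) every minimizer satisfies
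\[
\int_{B_\theta}\abs{D^kv}^p \le \theta^{m-1}\int_{B_1}\abs{D^kv}^p.
\]
Iteration gives~\eqref{flat}, because \(m-1>m-kp\).
\end{proof}

\begin{proof}[Proof of theorem~\ref{thmHolder}]
The statement is local, so we work with points \(x\) in a compact set and with small radii. Let \(u_{x,r}(z) = u(\exp_x(rz))\) for \(z \in B_1\). By proposition~\ref{propACL}, \(u_{x,r} \in \mathcal W\). In these coordinates, the density of \(r^{kp-m}E_{k,p}\) differs from the Euclidean quantity \(\abs{\nabla^kw}^p\) by at most \(Cr\abs{Jw}^p\). Hence \(u_{x,r}\) is a \(Cr\)--minimizer. Moreover, \(\Theta(u_{x,r},1)\) is comparable to
\[
\Theta_u(x,r) = \sum_{j=1}^k r^{j-m/p}\norm{\nabla^ju}_{L^p(B_r(x))},
\]
computed on geodesic balls with the metric of \(M\). We define
\[
\Sigma = \bigl\{x \in M \colon \liminf_{r\to0}\Theta_u(x,r)>0\bigr\}.
\]

We claim that every \(x_0 \notin \Sigma\) has a neighbourhood in which, for some \(\gamma \in (0,1)\) and all small \(r\),
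\begin{equation}\label{morrey}
\Theta_u(x,r) \le Cr^\gamma.
\end{equation}
If \(kp>m\), this holds near every point by lemma~\ref{lemLower}. If \(kp \le m\), we choose \(r_0\) such that both \(r_0\) and \(\Theta_u(x_0,2r_0)\) are small. For every \(x \in B_{r_0}(x_0)\), the map \(u_{x,r_0}\) then satisfies the assumptions of proposition~\ref{propDecay}. By iteration \(\Theta(u_{x,r_0},\theta^i) \le 2^{-i}\eps_0\), which gives~\eqref{morrey}.

It follows that \(\Sigma\) is closed. By Morrey's lemma, \(u\) is locally H\"older continuous outside \(\Sigma\). By lemma~\ref{lemLower}, a point \(x\) is not in \(\Sigma\) if
\[
\lim_{r\to0}r^{kp-m}\int_{B_r(x)}\sum_{j=1}^k\abs{\nabla^ju}^p=0.
\]
The integrand is locally integrable. This condition therefore holds everywhere if \(m \le kp\), and \(\mathcal H^{m-kp}\)--almost everywhere if \(m>kp\)~\cite[\S 2.4.3]{eg}. Lemma~\ref{lemFlat} completes the proof.
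\end{proof}

\subsection{Smoothness}
Once~\eqref{morrey} is known, the Euler--Lagrange equation can be derived and a bootstrap argument applies. The gain in the next lemma is in the spirit of Nirenberg's interpolation inequality with H\"older norms~\cite{nirenberg66}.

\begin{lemme}\label{lemBootstrap}
Let \(L\) be a scalar elliptic operator of order \(2k\) with smooth coefficients on \(\Omega\). Assume that \(u \in W^{k,2}_\loc \cap C^{0,\gamma}_\loc(\Omega,\R^\nu)\), with \(0<\gamma<1\), solves
\begin{equation}\label{system}
Lu = \sum_{\abs{\beta} \le k-1}\partial^\beta G_\beta,
\end{equation}
where \(G_\beta\) is a sum of monomials in \(Du,\dotsc,D^ku\) of weight at most \(s_\beta = 2k-\abs{\beta}\). Then \(u\) is smooth.
\end{lemme}

\begin{proof}
Assume that \(u \in W^{k,q}_\loc\) for some \(q \ge 2\). By the classical Gagliardo--Nirenberg inequality~\cite{nirenberg}, \(D^ju \in L^{qk/j}_\loc\). Thus \(G_\beta \in L^{q_\beta}_\loc\), with \(q_\beta = qk/s_\beta \ge 1\). A classical pseudodifferential operator of order \(-s\) maps \(L^t\) locally into the Besov space \(B^s_{t,\infty}\) for \(1 \le t \le \infty\); see~\cite[chapter 6]{triebel}. Given \(\zeta \in C^\infty_c(\Omega)\), a parametrix of \(L\) therefore provides a decomposition
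\[
\zeta u = \sum_\beta u_\beta, \qquad u_\beta \in B^{s_\beta}_{q_\beta,\infty}(\R^m).
\]
Let \(\pi_i\), \(i \ge 0\), be the Littlewood--Paley projections. Since \(\zeta u \in C^{0,\gamma}\), we have pointwise
\[
\abs{\pi_i(\zeta u)} \le \sum_\beta\min\bigl\{C2^{-i\gamma},\abs{\pi_iu_\beta}\bigr\}.
\]
Let \(\lambda>1\) and \(\vartheta_\beta = q_\beta/(\lambda q) = k/(\lambda s_\beta) \le k/(k+1)\). Then
\[
\norm{\pi_i(\zeta u)}_{L^{\lambda q}} \le C\sum_\beta 2^{-i\gamma(1-\vartheta_\beta)}\norm{\pi_iu_\beta}_{L^{q_\beta}}^{\vartheta_\beta} \le C\,2^{-i(\frac{\gamma}{k+1}+\frac k\lambda)}.
\]
For some \(\lambda>1\) depending only on \(k\) and \(\gamma\), we have \(\frac{\gamma}{k+1}+\frac k\lambda>k\), and hence \(u \in W^{k,\lambda q}_\loc\). By iteration, \(u \in W^{k,q}_\loc\) for every \(q<\infty\).

Finally, if \(u \in W^{k+i,q}_\loc\) for every \(q<\infty\), then \(G_\beta \in W^{i,q}_\loc\) for every \(q<\infty\). Elliptic regularity for~\eqref{system} gives \(u \in W^{k+i+1,q}_\loc\), and we conclude by induction on \(i\).
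\end{proof}

\begin{proof}[Proof of theorem~\ref{thmSmooth}]
Theorem~\ref{thmHolder} applies with \(p=2\). We work in a small coordinate ball in which~\eqref{morrey} holds, rescaled to \(B_1\).

We first check that \(u \in W^{k,2}_\loc\). If \(m \ge 2k\), then by~\eqref{morrey} the function \(f\) of proposition~\ref{propPotential} satisfies \(\int_{B_r(z)}f \le Cr^{m-k+\gamma}\) for \(z \in B_1\) and \(r \le 2\). Hence \(V\) is bounded, and \(u \in W^{k,2}\). If \(m<2k\), then~\eqref{kato} and the Sobolev embedding give \(\nabla^ju \in L^{2k/j}_\loc\) by downward induction, and we use~\eqref{monomials}.

By the classical Gagliardo--Nirenberg inequality, all monomials in \(Du,\dotsc,D^ku\) of weight at most \(2k\) are now locally integrable. For \(\varphi \in C^\infty_c(B_1,\R^\nu)\), the maps \(\Pi(u+t\varphi)\) are therefore competitors, and their energy can be differentiated under the integral sign. The energy density has the form
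\[
\langle a(x)D^ku,D^ku\rangle+b(x,u,Du,\dotsc,D^ku).
\]
Here \(a\) is smooth, symmetric and positive definite, and acts only on the indices of the domain. The term \(b\) is a sum of monomials of weight at most \(2k\), none of which contains two factors of order \(k\). The variation field is \(P(u)\varphi\), so that the Leibniz rule gives
\[
\int 2\langle aP(u)D^ku,D^k\varphi\rangle+\sum_{j=0}^k\int\langle G_j,D^j\varphi\rangle=0.
\]
Each \(G_j\) is a sum of monomials of weight at most \(2k-j\), and \(G_k\) does not involve \(D^ku\).

Since \(\nabla^ku\) is tangent to \(N\), the difference \(D^ku-P(u)D^ku\) is a sum of monomials of weight \(k\) that do not involve \(D^ku\), by~\eqref{monomials}. We absorb it in \(G_k\). One integration by parts then absorbs \(G_k\) in \(G_{k-1}\). We have obtained a system of the form~\eqref{system} with \(L = \operatorname{div}^k(aD^k)\), and lemma~\ref{lemBootstrap} applies.
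\end{proof}

\subsection{Size of the singular set}
Singularities can be forced by topology.

\begin{propo}\label{propSharp}
Let \(\ell = \lfloor kp \rfloor<m\) and \(c_1=\dotsb=c_{k-1}=1\). There exists a local minimizer \(u \colon \mathbb S^m \to \mathbb S^\ell\) of \(E_{k,p}\) such that \(\mathcal H^{m-\ell-1}(\Sigma)>0\) for every closed set \(\Sigma\) outside which \(u\) is continuous.
\end{propo}

\begin{proof}
We minimize among odd maps. This class contains the map \(x \mapsto x'/\abs{x'}\), where \(x' \in \R^{\ell+1}\) collects the first coordinates of \(x\), because \(kp<\ell+1\). A minimizer \(u\) exists by the compactness and lower semicontinuity properties of intrinsic spaces~\cite[propositions 3.9 and 3.10]{cvs}. A modification of \(u\) inside a hemisphere extends to an odd modification, so \(u\) is a local minimizer.

By the Borsuk--Ulam theorem, \(\Sigma\) meets every great sphere of dimension \(\ell+1\). A random such sphere meets a given ball of radius \(r\) with probability at most \(Cr^{m-\ell-1}\). Every cover of \(\Sigma\) by balls of radii \(r_i\) thus satisfies \(\sum_i r_i^{m-\ell-1} \ge 1/C\).
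\end{proof}

\section{The Gagliardo--Nirenberg inequality}\label{sectionGN}

The manifold \(N\) is now only complete. A bounded map has a compact essential range, and \(N\) can be modified outside a neighbourhood of this range into a closed manifold. Proposition~\ref{propACL} and lemma~\ref{lemSubmersion} therefore still apply.

We use the elementary inequality
\begin{equation}\label{landau}
\max\abs{X^{(i)}} \le C\int_0^1\bigl(\abs{X}+\abs{X^{(\mu)}}\bigr), \qquad 0 \le i<\mu,
\end{equation}
for vector-valued functions \(X \in W^{\mu,1}(0,1)\). For a curve \(c\), we set \(L = \int_0^1\abs{\dot c}\) and \(B = \norm{\nabla^kc}_{L^p}\). Applying~\eqref{landau} to the components of \(\dot c\) in a parallel orthonormal frame, we get
\begin{equation}\label{curve}
\max\abs{\nabla^jc} \le C(L+B) \qquad \text{for } 1 \le j<k.
\end{equation}
In the passage from curves to maps, we combine the one-dimensional covering argument of~\cite{nirenberg} with the invariance of the Liouville measure.

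\begin{proof}[Proof of theorem~\ref{thmGN}]
\emph{Step 1: (i) implies (ii).} In a chart of \(M\), let \(v(x) = \beta(\abs{x})\), where \(\beta\) is smooth and nonincreasing, equal to \(1\) near \(0\) and to \(0\) near the boundary of the chart. We extend \(v\) by \(0\) and set \(u = c \circ v\). By polar coordinates, the change of variable \(t=\beta(r)\) and~\eqref{curve},
\[
L \le C\norm{\nabla^1u}_{L^{kp}}, \qquad \norm{\nabla^ku}_{L^p} \le C(L+B).
\]
Inequality~\eqref{GN} with \(j=1\) gives \(L^k \le C(\osc c)^{k-1}(L+B)\). Hence \(L \le C\osc c+B\), and (ii) follows from~\eqref{curve}.

\emph{Step 2: (ii) implies (i).} We may assume that \(\varrho = \osc u>0\). Let \(SM\) be the unit tangent bundle with its Liouville measure. We define on \(SM\)
\[
h_0=0, \qquad h_j = \bigl(\abs{\nabla^ju}/\varrho\bigr)^{kp/j}, \qquad G_j(\xi) = \bigl(\abs{\nabla^ju(\xi,\cdot)}/\varrho\bigr)^{kp/j},
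\]
where \(\xi\) is the direction of the last differentiation. We have to show that \(\int h_j \le C\int h_k\) for \(1 \le j<k\). We argue by induction on \(j\), and we set \(h = h_{j-1}+h_k\), which is then integrable. Since \(h_j \le C\int G_j\) on each fibre, it suffices to prove that \(\int_{SM}G_j \le C\int_{SM}h\).

We apply lemma~\ref{lemSubmersion} to the submersion \((\xi,t) \mapsto \gamma_\xi(t) = \exp(t\xi)\). For almost every \(\xi\), the curve \(u \circ \gamma_\xi\) is of class \(W^{k,p}_\loc\), lies in \(S\) and has oscillation at most \(\varrho\). The successive covariant derivatives of \(\nabla^iu\) along \(\gamma_\xi\) are obtained by contracting \(\nabla^{i+1}u,\dotsc,\nabla^ku\) with \(\dot\gamma_\xi\). On every interval \(I\) of length \(\lambda\) we have, along this geodesic,
\[
\sup_I\abs{\nabla^ju(\dot\gamma_\xi,\cdot)} \le C\lambda^{-1}\fint_I\abs{\nabla^{j-1}u}+C\lambda^{k-j}\Bigl(\fint_I\abs{\nabla^ku}^p\Bigr)^{1/p},
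\]
where \(\abs{\nabla^0u}\) stands for \(\varrho\). For \(j=1\) this is (ii) after scaling. For \(j \ge 2\) it is~\eqref{landau}, applied to \(\nabla^{j-1}u\) in a parallel frame. By Jensen's inequality, there is a constant \(C_1\) such that
\begin{equation}\label{balance}
\int_Ih \le \lambda^{1-kp} \quad \text{implies} \quad \sup_IG_j \le C_1\lambda^{-kp}.
\end{equation}

Fix \(T>0\). We cover \([0,T]\) by consecutive intervals, taking each as long as possible subject to \(\lambda \le T\) and \(\int_Ih \le \lambda^{1-kp}\). Since \(kp>1\), finitely many intervals suffice, and they lie in \([0,2T]\). If \(\lambda=T\), then \(G_j \le C_1T^{-kp}\) on \(I\). Otherwise \(\int_Ih = \lambda^{1-kp}\), and \(\int_IG_j \le C_1\int_Ih\) by~\eqref{balance}. Thus, along almost every orbit of the geodesic flow,
\[
\int_0^T\bigl(G_j-C_1T^{-kp}\bigr)_+ \le C_1\int_0^{2T}h.
\]
We integrate over \(SM\). The flow preserves the measure, so that
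\[
\int_{SM}\bigl(G_j-C_1T^{-kp}\bigr)_+ \le 2C_1\int_{SM}h.
\]
It remains to let \(T \to \infty\).

\emph{Step 3: compact sets.} If \(S\) is compact and contains a unit speed geodesic \(\gamma \colon \R \to N\), then the curves \(t \mapsto \gamma(\lambda t)\) violate (ii) as \(\lambda \to \infty\).

Conversely, assume that (ii) fails. There are curves \(c_i\) in \(S\) such that, with \(\lambda_i = \max\abs{\dot c_i}>0\),
\[
\osc c_i+\norm{\nabla^kc_i}_{L^p} = o(\lambda_i).
\]
Write \(\dot c_i = \lambda_ie_iX_i\), where \(e_i\) is a parallel orthonormal frame. Then \(\max\abs{X_i}=1\) and \(X_i^{(k-1)} \to 0\) in \(L^1\). By Taylor's formula, a subsequence of \((X_i)\) converges uniformly to a nonzero polynomial \(X\).

If \((\lambda_i)\) had a bounded subsequence, then in an isometric embedding the frames \(e_i\) would be equi-Lipschitz and would subconverge uniformly to a frame \(e\). We would get \((c_i(t)-c_i(0))/\lambda_i \to \int_0^teX\), which does not vanish identically. This contradicts \(\osc c_i = o(\lambda_i)\). Thus \(\lambda_i \to \infty\).

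Choose \(t_0 \in (0,1)\) with \(X(t_0) \ne 0\). In the parallel frames, the velocities of the curves \(s \mapsto c_i(t_0+s/\lambda_i)\) converge locally uniformly to the constant \(X(t_0)\). By compactness and continuous dependence for differential equations in the frame bundle, these curves subconverge to a nonconstant geodesic \(\R \to S\).

\emph{Step 4: Cartan--Hadamard manifolds.} By the Hessian comparison theorem, the function \(g = \frac12d_N(c,c(0))^2\) satisfies
\[
\abs{g'} \le (\osc c)\abs{\dot c}, \qquad g'' \ge \abs{\dot c}^2-(\osc c)\abs{\nabla^2c}.
\]
Integrating and using~\eqref{curve}, we obtain \(L^2 \le \int_0^1\abs{\dot c}^2 \le C(\osc c)(L+B)\). We conclude as in step 1.
\end{proof}

When \(S\) is not compact, the absence of bounded geodesics does not give a uniform constant.

\begin{example}
Let \(N\) be the plane with the metric \(dr^2+\tanh^2 r\,d\theta^2\). The function \(\log\cosh r\) is strictly convex, so \(N\) has no bounded nonconstant complete geodesic. Hence~\eqref{GN} holds for maps into each compact subset of \(N\). On the other hand, the circles \(\{r=r_0\}\) have diameter at most \(\pi\) and a constant geodesic curvature \(\kappa(r_0)\) that tends to \(0\) as \(r_0 \to \infty\). Travelling along them with speed \(\lambda\) gives \(\abs{\nabla^kc} = \lambda^k\kappa(r_0)^{k-1}\). Letting \(r_0 \to \infty\) and then \(\lambda \to \infty\), we see that (ii) fails for \(S=N\).
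\end{example}

\end{document}
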